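\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\eps{\varepsilon}
\def\M{\mathrm M}
\def\A{\mathrm A}
\def\Hs{\mathrm H}
\def\MA{\mathrm{MA}}
\def\MD{\mathrm{MD}}
\def\En{\mathcal E}
\def\D{\mathsf D}
\def\ind{\mathbf 1}
\def\ii{\mathbf i}
\def\jj{\mathbf j}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Arbitrary directions at the critical exponent]{Averages along arbitrary directions\\ at the critical exponent}
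\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 42B25. Secondary: 31C10, 35J96, 52A38}
\keywords{Directional maximal operators, sticky Kakeya-type sets, convex bodies, quaternionic Monge--Amp\`ere equation}

\begin{abstract}
We prove two estimates at the critical exponent $p=n$ for averages along arbitrary directions in $\R^n$. Both have the optimal logarithmic growth, and neither depends on separation or eccentricity. First, a set which contains a fixed proportion of every segment in a sticky family with $N$ arbitrary directions has volume at least $c(\log N)^{1-n}$. This follows from a bound for the multiplicity of a family of segments which charges only the scales at which the slope changes. Second, the maximal operator of $N$ arbitrary convex bodies has $L^n$ operator norm at most $C\log N$. The proofs use a Monge--Amp\`ere energy which is superharmonic in a quaternionic time variable. The main new ingredient is an exact evaluation of the divergent part of this energy, which removes the number of scales from the estimate. The $L^n$ bound for the full maximal operator along $N$ directions remains open.
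\end{abstract}
\maketitle

\section{Introduction}
This paper concerns averages over segments in $\R^n$, $n\geq2$, whose directions are not assumed to be separated. A finite set $V\subset\mathbb S^{n-1}$ defines the maximal operator
\[
\M_Vf(x)\coloneqq\sup_{v\in V,\ r>0}\frac1{2r}\int_{-r}^r|f(x+tv)|\,\d t .
\]
In the plane, Katz \cite{KatzDuke} proved that its $L^2$ norm is $O(\log N)$ whenever $\#V\leq N$. In $\R^n$, radial examples force power growth on $L^p$ for $p<n$, and the basic question is whether
\begin{equation}\label{eq:conj}
\sup_{\#V\leq N}\|\M_V\|_{L^n(\R^n)\to L^n(\R^n)}\leq C_{n,\eps}N^\eps\qquad\text{for all }\eps>0 .
\end{equation}
This contains the Kakeya maximal estimate, but it asks for more. Kakeya estimates are expressed in terms of the width $\delta$ of the tubes, and $\delta$ has no lower bound in terms of $N$. Even a loss of $\log(1/\delta)$ gives no information on \eqref{eq:conj}.

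We do not prove \eqref{eq:conj}. We prove estimates of the same type, in every dimension and with the sharp power of $\log N$, in two settings. In the first, the number of tubes is unrestricted and the directions are selected in a sticky way. In the second, the number of tubes is at most $N$ and nothing else is assumed.

\subsection{Principal results}
Throughout, $d\coloneqq n-1$, $q\coloneqq n/(n-1)$ and $Q_0\coloneqq[0,1)^d$. Points of $\R^n$ are written $(t,x)\in\R\times\R^d$, and $\ell(Q)$ is the side of a cube $Q$. Implicit constants, and those denoted by $c$ or $C$, depend only on $n$.

A \emph{slope field} is a measurable map $v:Q_0\to[-2,2]^d$. It selects one segment through each point of $\{0\}\times Q_0$, and we set
\[
\A_vf(x)\coloneqq\int_{-1}^1f(t,x+tv(x))\,\d t,\qquad x\in Q_0 .
\]
We call $v$ \emph{$\Lambda$-sticky} if each coordinate of $v$ oscillates by at most $\Lambda\ell(Q)$ on every dyadic cube $Q\subset Q_0$.

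\begin{theorem}\label{thm:sticky}
Let $N,\Lambda\geq2$, and let $v$ be a $\Lambda$-sticky slope field with at most $N$ values. Then
\begin{equation}\label{eq:sticky}
\|\A_vf\|_{L^1(Q_0)}\leq C\,(\log N\,\log\Lambda)^{\frac{n-1}n}\,\|f\|_{L^n(\R^n)} .
\end{equation}
In particular, a measurable set which contains a proportion $\lambda$ of each selected segment has volume at least $c\lambda^n(\log N\log\Lambda)^{1-n}$. The power of $\log N$ is optimal, already for $\Lambda=2$.
\end{theorem}

The $N$ slopes are arbitrary, and the estimate has subpower growth as long as $\log\Lambda=N^{o(1)}$. Sticky selections are the standard source of lower bounds for maximal operators along general sets of directions; see \cite{KatzCantor,BK,Bateman,KP}. Theorem~\ref{thm:sticky} shows that the compression they produce is never more than $(\log N)^{n-1}$.

Theorem~\ref{thm:sticky} is a case of an inequality for all slope fields which are constant on small dyadic cubes. A \emph{tree} is a finite family $\mathcal S$ of dyadic subcubes of $Q_0$, with $Q_0\in\mathcal S$, together with vectors $w_Q\in[-2,2]^d$, $Q\in\mathcal S$. It \emph{represents} $v$ if $v(x)=w_Q$ whenever $Q$ is the smallest cube of $\mathcal S$ containing $x$. For $Q\neq Q_0$, let $\widehat Q$ be the smallest cube of $\mathcal S$ strictly containing $Q$; we call $Q$ a \emph{child} of $\widehat Q$. The \emph{cost} of the tree is
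\begin{equation}\label{eq:cost}
\D\coloneqq1+\sum_{Q\in\mathcal S\setminus\{Q_0\}}|Q|\log\Big(2+\frac{|w_Q-w_{\widehat Q}|}{\ell(Q)}\Big).
\end{equation}

\begin{theorem}\label{thm:tree}
If $v$ is represented by a tree of cost $\D$, then
\[
\|\A_vf\|_{L^1(Q_0)}\leq C\,\D^{\frac{n-1}n}\,\|f\|_{L^n(\R^n)} .
\]
\end{theorem}

The ratio $\ell(\widehat Q)/\ell(Q)$ does not appear in \eqref{eq:cost}. Thus a range of scales on which the slope does not change is free, however long it is.

The last result has no hypothesis of stickiness, and allows all lengths and shapes. A \emph{convex body} is a compact convex set with nonempty interior. For a family $\mathcal K$ of convex bodies, let
\[
\M_{\mathcal K}f\coloneqq\sup_{K\in\mathcal K}\frac{\ind_K}{|K|}\int_K|f| .
\]

\begin{theorem}\label{thm:bodies}
For $N\geq2$,
\[
c\log N\leq\sup_{\#\mathcal K\leq N}\|\M_{\mathcal K}\|_{L^n(\R^n)\to L^n(\R^n)}\leq C\log N .
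\]
\end{theorem}

For $n\geq3$, work on arbitrary directions has concentrated on $L^2$, where the growth is a power of $N$. Demeter \cite{Demeter} obtained the exponent $1/4$ for single-scale averages in $\R^3$. Di Plinio and Parissis brought polynomial partitioning to the problem \cite{DPvar}, and recently reached the same exponent for $\M_V$ through an estimate for algebraic curves of directions \cite{DPcurves}. That paper is our starting point. We refer to \cite{DPsurvey} for the history of the subject.

At the critical exponent, the closest results concern tubes of a fixed width $\delta$. The planar estimate is due to C\'ordoba \cite{Cordoba}. Wang and Zahl proved the sticky and the general Kakeya set conjectures in $\R^3$ \cite{WZsticky,WZ}, and the maximal conjecture in $\R^3$ is the subject of \cite{OA3}. OpenAI has since announced the local smoothing conjecture in every dimension, and with it the Kakeya maximal estimate with a loss polylogarithmic in $1/\delta$ \cite{OAls}. See also the account by X.~Wang \cite{XWang}, which draws on the quaternionic Monge--Amp\`ere equation. We claim no priority for the use of this equation, or for estimates at a fixed width. What is new here is that the bounds do not involve $\delta$. Our proofs do not rely on any of these Kakeya estimates.

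\subsection{Applications}
The first consequence concerns tubes of different widths. Their overlap is controlled by the entropy of their cross-sections.

\begin{corollary}\label{cor:entropy}
Let $\mathcal Q$ be a finite partition of $Q_0$ into dyadic cubes, and let $v$ be constant on each of them. Then
\[
\|\A_vf\|_{L^1(Q_0)}\lesssim\Big(1+\sum_{Q\in\mathcal Q}|Q|\log\frac1{|Q|}\Big)^{\frac{n-1}n}\|f\|_{L^n(\R^n)} .
\]
\end{corollary}

This is Theorem~\ref{thm:tree} with $\mathcal S=\mathcal Q\cup\{Q_0\}$. The next statement follows by applying Theorem~\ref{thm:bodies} to the dilated bodies and to the indicator function of $\bigcup_iK_i$.

\begin{corollary}\label{cor:double}
Let $K_1,\dots,K_N\subset\R^n$ be convex bodies, $N\geq2$, and let $2K_i$ be the dilate of $K_i$ by the factor $2$ about one of its points. Then
\[
\Big|\bigcup_i2K_i\Big|\lesssim(\log N)^n\Big|\bigcup_iK_i\Big| .
\]
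\end{corollary}

\subsection{The mechanism of the proof}
Think of the segments as particles $x+tv(x)$ moving in $\R^d$. Over a finite field, a Vandermonde determinant of their positions is a polynomial in $t$ whose zeros count collisions. This is a form of Dvir's argument \cite{Dvir}, and Arsovski's $p$-adic proof \cite{Arsovski} suggests how a multiscale version should scale.

In place of the determinant, we let $t$ become a quaternion $\tau$, spread each particle over a ball of radius about $\eps$ in $\HH^d$, and take the Monge--Amp\`ere energy $E(\tau)$ of the resulting density. This function is superharmonic in $\tau$, and it is large near the times at which many particles collide. The multiplicity of the segments is therefore controlled by $E(0)-\inf E$.

The value $E(0)$ is of order $\log(1/\eps)$. Using only $E\geq0$, one obtains an estimate at a fixed width. Together with a covering of the space of ellipsoids, this gives Theorem~\ref{thm:bodies}.

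For Theorem~\ref{thm:tree} the width must disappear. We show that, with an explicit dimensional constant $\kappa$,
\[
E(0)\leq\frac{d\kappa}n\log\frac1\eps+C,\qquad E(\tau)\geq\frac{d\kappa}n\log\frac1\eps-C\D\quad\text{for }|\tau|<3 .
\]
The leading constants agree, so the divergent terms cancel and we may let $\eps\to0$. For the second inequality we build a test function by lowering a potential along the tree, one cube at a time. Each step has a price which can be computed locally, whatever the rest of the configuration is.

\subsubsection*{Structure of the paper}
Section~\ref{sec:energy} defines the energy and bounds it from above. Section~\ref{sec:lower} contains the lowering procedure, which gives all the lower bounds. Section~\ref{sec:time} proves superharmonicity and derives the multiplicity estimate. Theorems~\ref{thm:sticky} and~\ref{thm:tree} are proved in Section~\ref{sec:trees}, and Theorem~\ref{thm:bodies} in Section~\ref{sec:bodies}.

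\section{The quaternionic Monge--Amp\`ere energy}\label{sec:energy}
The material of this section has well-known complex counterparts. The energy is modeled on that of \cite{BBGZ}, and the proof of Lemma~\ref{lem:upper}(i) follows B\l ocki \cite{Blocki}.

\subsection{Hessians and mixed discriminants}
Let $\mathbf e_0=1$, $\mathbf e_1=\ii$, $\mathbf e_2=\jj$, $\mathbf e_3=\ii\jj$, and write $X\in\HH^m$ as $X=\sum_\alpha x^\alpha\mathbf e_\alpha$ with $x^\alpha\in\R^m$. The quaternionic Hessian of a smooth real function $u$ is the Hermitian matrix
\[
(\Hs u)_{jk}\coloneqq\sum_{\alpha,\beta=0}^3\mathbf e_\alpha\overline{\mathbf e}_\beta\,\frac{\partial^2u}{\partial x^\alpha_j\partial x^\beta_k}.
\]
For $b\in\HH^m$, with $\Delta_\tau$ the Laplacian of $\HH=\R^4$,
\begin{equation}\label{eq:line}
b^*\,\Hs u(X)\,b=\Delta_\tau\big[u(X+b\tau)\big]\big|_{\tau=0} .
\end{equation}
We say that $u$ is \emph{plurisubharmonic} if $\Hs u\geq0$.

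We write $\det$ for the Moore determinant and use the following standard facts \cite[\S1]{Alesker}. It is a real homogeneous polynomial of degree $m$ on Hermitian matrices, equal to the product of the eigenvalues. It agrees with the usual determinant on complex Hermitian matrices, and $\det(T^*AT)=\det A\,\det(T^*T)$. Its polarization $\MD(A_1,\dots,A_m)$ is nonnegative when all $A_i\geq0$. Hence $\det$ is increasing and superadditive on nonnegative matrices. Completing the square gives, for $A>0$,
\begin{equation}\label{eq:schur}
\det\mathbf A=\det A\cdot\min_{b\in\HH^{m-1}}\binom1b^{\!*}\mathbf A\binom1b,\qquad\mathbf A=\begin{pmatrix}a_0&a^*\\a&A\end{pmatrix}.
\end{equation}
Differentiating in $a_0$ and using unitary invariance, we get for every Hermitian $\mathbf A$ and every unit vector $\xi\in\HH^m$
\begin{equation}\label{eq:rankone}
\MD(\xi\xi^*,\mathbf A,\dots,\mathbf A)=\tfrac1m\det\big(\mathbf A|_{\xi^\perp}\big),
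\end{equation}
where $\mathbf A|_{\xi^\perp}$ is the restriction of the form to $\{b:\xi^*b=0\}$. We abbreviate $\MA(u)\coloneqq\det\Hs u$ and $\MD(u_1,\dots,u_m)\coloneqq\MD(\Hs u_1,\dots,\Hs u_m)$.

\begin{lemma}\label{lem:div}
Let $u_2,\dots,u_m$ be smooth, and let $a$ be the real symmetric matrix field on $\R^{4m}=\HH^m$ with $\langle a\xi,\xi\rangle=\MD(\xi\xi^*,\Hs u_2,\dots,\Hs u_m)$. Then
\[
\MD(\phi,u_2,\dots,u_m)=\dv(a\nabla\phi)
\]
for all smooth $\phi$. If the $u_i$ are plurisubharmonic, then $a\geq0$.
\end{lemma}

\begin{proof}
The function $\frac12\langle\xi,X\rangle^2$ has real Hessian $\xi\otimes\xi$ and quaternionic Hessian $\xi\xi^*$. By linearity, $\MD(\phi,u_2,\dots,u_m)=\operatorname{tr}(a\nabla^2\phi)$. The assertion $a\geq0$ follows from the positivity of $\MD$.

It remains to show that $\dv a=0$. This identity is multilinear in the $u_i$ with constant coefficients, so we may take $u_i=\e^{\langle\xi_i,X\rangle}$. Then $a=a_0\,u_2\cdots u_m$, where $\langle a_0\xi,\xi\rangle=\MD(\xi\xi^*,\xi_2\xi_2^*,\dots,\xi_m\xi_m^*)\geq0$. Every linear combination of $\xi_2\xi_2^*,\dots,\xi_m\xi_m^*$ is singular, so this form vanishes at each $\xi_i$. Thus $a_0\xi_i=0$, and $\dv a=a(\xi_2+\dots+\xi_m)=0$.
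\end{proof}

\subsection{The energy}
From now on $\Omega$ is the ball of radius $R\coloneqq100d$ about the origin of $\HH^d$. Let $\mathcal P$ be the convex cone of plurisubharmonic $u\in\mathcal C^\infty(\overline\Omega)$ which vanish on $\partial\Omega$. Its elements are nonpositive. We need one existence theorem, due to Zhu \cite[Corollary 1.3]{Zhu}.

\begin{proposition}\label{prop:zhu}
Let $F\in\mathcal C^\infty(\overline\Omega\times\R)$ be positive and nondecreasing in the last variable. Then there is a unique $u\in\mathcal P$ with $\MA(u)=F(X,u)$.
\end{proposition}

For $u\in\mathcal P$ and a bounded function $\nu\geq0$ on $\Omega$, define
\[
I(u)\coloneqq\frac1n\int_\Omega|u|\,\MA(u),\qquad\En(\nu)\coloneqq\sup_{u\in\mathcal P}\Big(\int_\Omega|u|\,\nu-I(u)\Big)\geq0 .
\]
By Lemma~\ref{lem:div}, the form $\int u_0\,\MD(u_1,\dots,u_d)$ is symmetric on functions vanishing on $\partial\Omega$. Hence the first derivative of $I$ at $u$, in such a direction $\phi$, is $-\int\phi\,\MA(u)$. The second derivative is $d\int\langle a\nabla\phi,\nabla\phi\rangle\geq0$. Consequently
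\begin{equation}\label{eq:convex}
I(u')\geq I(u)-\int(u'-u)\,\MA(u),\qquad u,u'\in\mathcal P .
\end{equation}
It follows that if $\nu=\MA(u)$ with $u\in\mathcal P$, then
\begin{equation}\label{eq:attained}
\En(\nu)=\int|u|\,\nu-I(u)=\frac dn\int|u|\,\nu .
\end{equation}
The functional $\En$ is increasing, convex and homogeneous of degree $q$, and $\En(1)<\infty$ by \eqref{eq:attained}. So $\En^{1/q}$ is subadditive, and
\begin{equation}\label{eq:cont}
|\En(\nu)^{1/q}-\En(\nu')^{1/q}|\lesssim\|\nu-\nu'\|_\infty .
\end{equation}

\subsection{Densities concentrated near a complex subspace}
Write $X=z+\eta\jj$, with $z=x^0+\ii x^1$ and $\eta=x^2+\ii x^3$ in $\C^d$, and identify $\C^d$ with $\{\eta=0\}$. If $u$ depends only on $\eta$, then $\Hs u=(4\,\partial^2u/\partial\overline\eta_j\partial\eta_k)$.

Fix a smooth convex function $h$ on $\R$ with $h(y)=0$ for $y\leq-1$ and $h(y)=y$ for $y\geq1$. For $s\in\R$, the Hessian of $u=h(\log|\eta|+s)$ has the eigenvalue $h''/|\eta|^2$ once and the eigenvalue $2h'/|\eta|^2$ with multiplicity $d-1$. Polar coordinates give, for every continuous $\psi$,
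\begin{equation}\label{eq:radial}
\int_{\C^d}\psi\big(h'(\log|\eta|+s)\big)\,\MA(u)\,\d\eta=\kappa\int_0^1\psi(p)\,\d(p^d),\qquad\kappa\coloneqq\frac{2^{d-1}|\mathbb S^{2d-1}|}d .
\end{equation}
For $0<\eps<\frac1{10}$ put
\[
L\coloneqq\log(1/\eps),\qquad h_\eps\coloneqq h(\log|\eta|+L)-L,\qquad\beta_\eps\coloneqq\MA(h_\eps).
\]
Then $h_\eps$ is plurisubharmonic and $-L\leq h_\eps\leq\log R$ on $\Omega$. The function $\beta_\eps(\eta)$ is supported in $|\eta|\leq\e\eps$, and $\int\beta_\eps\,\d\eta=\kappa$.

\begin{lemma}\label{lem:upper}
Let $G\geq0$ be smooth on $\C^d$, and suppose that $\nu\coloneqq G(z)\beta_\eps(\eta)$ is supported in $\Omega$. Then:
\begin{enumerate}
\item[\textup{(i)}] $\En(\nu)\lesssim L\int G^q\,\d z$;
\item[\textup{(ii)}] if $G\leq1$, then $\En(\nu)\leq\frac{d\kappa}n(L+C)\int G\,\d z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $w\coloneqq h_\eps-\log R$, so that $-CL\leq w\leq0$. For $u\in\mathcal P$ and $1\leq k\leq n$, put
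\[
T_k\coloneqq\int|u|^k\,\MD(w,\dots,w,u,\dots,u),
\]
with $k-1$ entries equal to $w$. If $k\geq2$, then $|u|^k=(-u)^k$ vanishes to second order on $\partial\Omega$, so Lemma~\ref{lem:div} allows us to exchange it with one entry $w$. Since $w\leq0$ and $\Hs(|u|^k)\geq-k|u|^{k-1}\Hs u$, this gives $T_k\lesssim LT_{k-1}$. Therefore
\[
\int|u|^n\beta_\eps=T_n\lesssim L^dT_1=nL^dI(u).
\]
By the inequalities of H\"older and Young, and because $dq=n$,
\[
\int|u|\,\nu\leq C\Big(\int G^q\Big)^{1/q}\big(L^dI(u)\big)^{1/n}\leq I(u)+CL\int G^q .
\]

(ii) For $0<\gamma<1$, let $u\in\mathcal P$ solve $\MA(u)=\nu+\gamma$. The plurisubharmonic function $w\coloneqq h_\eps+|X|^2-R^2-\log R$ is nonpositive, and $\MA(w)\geq\beta_\eps+8^d>\MA(u)$. At an interior maximum of $w-u$ we would have $0\leq\Hs w\leq\Hs u$, which is impossible. Hence $u\geq w\geq-L-C$. By \eqref{eq:attained},
\[
\En(\nu)\leq\En(\nu+\gamma)\leq\frac dn(L+C)\int_\Omega(\nu+\gamma).
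\]
Now let $\gamma\to0$.
\end{proof}

\section{Lowering a potential near a cube}\label{sec:lower}
Lower bounds for $\En(\nu)$ require elements of $\mathcal P$ which are very negative on the support of $\nu$, and for which $I$ is small. The next proposition adds a logarithmic well to a given potential. The increase of $I$ is bounded independently of that potential, with an exact leading constant.

\begin{proposition}\label{prop:lower}
Let $P\subset\C^d=\R^{2d}$ be a cube of side $\ell\geq\eps$, and let $P_1,\dots,P_k$, $k\geq0$, be disjoint subcubes of sides at least $\eps$. Put $r(z)\coloneqq\ell(P_i)$ on $P_i$, and $r(z)\coloneqq\eps$ on the rest of $P$. Let $Y\in\HH^d$, and assume that
\[
O\coloneqq\{X:\dist(X-Y,P)<6\ell\}\subset\Omega .
\]
Let $\lambda>0$, and let $u\in\mathcal P$ satisfy $u\leq a$ on $O$ for some $a\in\R$. Then there is $u'\in\mathcal P$ with $u'\leq u$ such that
\begin{align}
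u'(X)&\leq a+\lambda\Big(1+\log\frac{\max\{|X-Y-z|,r(z)\}}\ell\Big),\qquad X\in O,\ z\in P,\label{eq:well}\\
I(u')&\leq I(u)+\lambda^n\Big(\frac\kappa n\int_P\log\frac\ell{r(z)}\,\d z+C|P|\Big).\label{eq:price}
\end{align}
\end{proposition}

We first treat a general obstacle which is lowered continuously. The obstacle need not be plurisubharmonic. To stay among smooth functions we use the exponential penalization of Berman \cite{Berman}. Write $\det_+A\coloneqq\det A$ if $A\geq0$, and $\det_+A\coloneqq0$ otherwise. This is a continuous function of $A$.

\begin{lemma}\label{lem:obstacle}
Let $O\subset\Omega$ be open, and let $u\in\mathcal P$ satisfy $u\leq a$ on $O$. Let $p_s\geq0$, $s_0\leq s\leq s_1$, be smooth functions supported in a fixed compact subset of $O$, measurable in $s$ and bounded in every $\mathcal C^k$ norm. Put $b_s\coloneqq-\int_{s_0}^sp_\sigma\,\d\sigma$. For each $\gamma>0$ there is $u'\in\mathcal P$ with $u'\leq u$ on $\Omega$, with $u'\leq a+b_{s_1}$ on $O$, and with
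\[
I(u')\leq I(u)+\int_{s_0}^{s_1}\!\!\int_\Omega p_s\,{\det}_+\Hs b_s\,\d X\,\d s+\gamma .
\]
\end{lemma}

\begin{proof}
The function $\det_+\Hs b_s$ is continuous in $(s,X)$ and compactly supported in $O$. Choose $F_s\geq\det_+\Hs b_s$, smooth in $(s,X)$ and compactly supported in $O$, such that
\[
\iint p_sF_s\leq\iint p_s\,{\det}_+\Hs b_s+\gamma/2 .
\]
Let $F\coloneqq\MA(u)+1$, and let $M$ be a large parameter. By Proposition~\ref{prop:zhu}, there is $u_s\in\mathcal P$ with
\begin{equation}\label{eq:penal}
\MA(u_s)=\e^{M(u_s-u)}F+\e^{M(u_s-a-b_s)}F_s .
\end{equation}
By \eqref{eq:convex} and the convexity of the exponential, $u_s$ minimizes over $\mathcal P$ the functional
\[
J_s(\phi)\coloneqq I(\phi)+\frac1M\int_\Omega\big(\e^{M(\phi-u)}F+\e^{M(\phi-a-b_s)}F_s\big).
\]

At a positive maximum of $u_s-u$ we would have $\MA(u_s)\leq\MA(u)<F$, contrary to \eqref{eq:penal}. Thus $u_s\leq u$. In particular, $u_s-a-b_s\leq0$ on $O$ outside the support of $b_s$. If this function were positive somewhere in $O$, it would attain a positive maximum there. At that point $0\leq\Hs u_s\leq\Hs b_s$, so $\MA(u_s)\leq F_s$, again contrary to \eqref{eq:penal}. Thus $u_s\leq a+b_s$ on $O$.

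Using this inequality and minimality, we get for $s<s'$
\begin{align*}
J_{s'}(u_{s'})-J_s(u_s)&\leq J_{s'}(u_s)-J_s(u_s)\leq\frac1M\int_\Omega\big|\e^{M(b_s-b_{s'})}F_{s'}-F_s\big|\\
&\leq\int_s^{s'}\!\!\int_\Omega p_\sigma F_\sigma\,\d X\,\d\sigma+\frac{B(s'-s)}M+O\big((s'-s)^2\big).
\end{align*}
Here $B$ depends on the data but not on $M$, while the last term may depend on $M$. Sum over a partition of $[s_0,s_1]$ and let its mesh tend to zero. Since $u\leq a$ on $O$, we also have $J_{s_0}(u_{s_0})\leq J_{s_0}(u)\leq I(u)+M^{-1}\int(F+F_{s_0})$. Altogether,
\[
I(u_{s_1})\leq J_{s_1}(u_{s_1})\leq I(u)+\iint p_sF_s+\frac{B'}M,
\]
with $B'$ independent of $M$. Take $u'\coloneqq u_{s_1}$ with $M$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We construct a family $p_s$, and then apply Lemma~\ref{lem:obstacle} to $\lambda p_s(\cdot-Y)$. Let $s_0\coloneqq\log(1/\ell)$, $s_1\coloneqq\log(1/\eps)$, and
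\[
G_s\coloneqq\{z\in P:r(z)\leq\e^{-s}\},\qquad\text{so that}\qquad\int_{s_0}^{s_1}|G_s|\,\d s=\int_P\log\frac\ell{r(z)}\,\d z .
\]
Let $\chi_s$ be the indicator function of the $2\e^{-s}$-neighborhood of $G_s$, mollified at scale $\e^{-s}$. It equals $1$ on the $\e^{-s}$-neighborhood of $G_s$, and vanishes outside the $3\e^{-s}$-neighborhood, which we call $N_s$. Set
\[
p_s(X)\coloneqq\chi_s(z)\big(1-h'(\log|\eta|+s)\big).
\]
These functions are supported within distance $5\ell$ of $P$.

Let $z'\in P$ and $\rho\coloneqq\max\{|X-z'|,r(z')\}$. If $s_0\leq s\leq\log(1/\rho)-1$, then $z'\in G_s$ and $p_s(X)=1$. Hence $b_{s_1}(X)\leq1+\log(\rho/\ell)$, which gives \eqref{eq:well}.

For \eqref{eq:price} we must integrate
\[
\Theta(s,z)\coloneqq\int_{\C^d}p_s\,{\det}_+\Hs b_s\,\d\eta .
\]
Since $|\nabla^2p_\sigma|\lesssim\e^{2\sigma}$, we have $|\Hs b_s|\lesssim\e^{2s}$. Also $|\eta|\leq\e^{1-s}$ on the support of $p_s$. Thus $\Theta(s,\cdot)\lesssim\ind_{N_s}$.

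Suppose now that $z\in G_s$ and $s>s_0+2$. Then $\chi_\sigma=1$ near $z$ for every $\sigma\leq s$, and there
\[
b_s=h(\log|\eta|+s)-h(\log|\eta|+s_0)-(s-s_0).
\]
The middle term vanishes near the support of $p_s$. By \eqref{eq:radial},
\[
\Theta(s,z)=\kappa\int_0^1(1-p)\,\d(p^d)=\frac\kappa n .
\]
These pairs $(s,z)$ give the main term of \eqref{eq:price}.

The range $s\leq s_0+2$ contributes $O(|P|)$. A point of $N_s\setminus G_s$ lies either outside $P$ or in a cube $P_i$ with $\ell(P_i)>\e^{-s}$. In both cases it is within $3\e^{-s}$ of the boundary of that cube. Therefore
\[
\int_{s_0}^{s_1}|N_s\setminus G_s|\,\d s\lesssim\sum_{P'\in\{P,P_1,\dots,P_k\}}\ \int_{\e^{-s}\leq\ell(P')}\ell(P')^{2d-1}\e^{-s}\,\d s\lesssim|P| .
\]
Multiplying $p_s$ by $\lambda$ multiplies $\Theta$ by $\lambda^n$. Lemma~\ref{lem:obstacle}, with $\gamma=\lambda^n|P|$, completes the proof.
\end{proof}

\section{Quaternionic time and the multiplicity estimate}\label{sec:time}
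Fix a slope field $v$ and a bounded measurable function $g\geq0$ on $Q_0$. Let $\mu_t$ be the image of the measure $g\,\d x$ under $x\mapsto x+tv(x)$. For a negative power $\delta$ of $2$, let $\mu_t^\delta$ be the function equal to $\mu_t(Q)/|Q|$ on each dyadic cube $Q$ of side $\delta$. In this section $\delta$ is smaller than a dimensional constant, and
\[
\eps\coloneqq\delta^2,\qquad L=\log(1/\eps).
\]

Let $P_0\coloneqq Q_0+\ii Q_0\subset\C^d$, and extend $v$ and $g$ to $P_0$ as functions of $\operatorname{Re}z$. Let $\phi_\eps\geq0$ be a smooth function on $\C^d$ with integral $1$, supported in $|z|\leq\eps$. Then $\Phi_\eps(X)\coloneqq\phi_\eps(z)\beta_\eps(\eta)$ has integral $\kappa$ and is supported in $|X|\leq3\eps$. Write $B_\rho\coloneqq\{\tau\in\HH:|\tau|<\rho\}$. For $\tau\in B_3$ define
\[
\nu_\tau(X)\coloneqq\int_{P_0}\Phi_\eps\big(X-z-v(z)\tau\big)\,g(z)\,\d z,\qquad E(\tau)\coloneqq\En(\nu_\tau).
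\]
By the choice of $R$, the supports of these densities, and all sets $O$ used below, lie in $\Omega$. Note that
\begin{equation}\label{eq:nu0}
\nu_0=G(z)\beta_\eps(\eta),\qquad G\coloneqq(g\ind_{P_0})*\phi_\eps .
\end{equation}

\begin{proposition}\label{prop:main}
Suppose that $E\geq E_0\geq0$ on $B_3$. Then
\[
\int_{-1}^1\Big(c\,\|\mu_t^\delta\|_q^q-\frac{E_0}L\Big)_+\frac{\d t}{|t|+\eps}\lesssim E(0)-E_0 .
\]
\end{proposition}

The choice $E_0=0$, with \eqref{eq:nu0} and Lemma~\ref{lem:upper}(i), already gives
\begin{equation}\label{eq:fixed}
\int_{-1}^1\|\mu_t^\delta\|_q^q\,\frac{\d t}{|t|+\delta}\lesssim\log(1/\delta)\,\|g\|_q^q .
\end{equation}
The proposition follows from three lemmas.

\subsection{Superharmonicity}

\begin{lemma}\label{lem:super}
The function $E$ is continuous and superharmonic on $B_3$.
\end{lemma}

\begin{proof}
By \eqref{eq:cont}, it suffices to treat $E_\gamma(\tau)\coloneqq\En(\nu_\tau+\gamma)$ for a constant $\gamma>0$. Let $U_\tau\in\mathcal P$ solve $\MA(U_\tau)=\nu_\tau+\gamma$. The linearized equation is uniformly elliptic and has no term of order zero. By the implicit function theorem, $U(\tau,X)\coloneqq U_\tau(X)$ is smooth on $B_3\times\overline\Omega$. Let $\mathbf H$ be its quaternionic Hessian in all $n$ variables $(\tau,X)$. By \eqref{eq:attained},
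\begin{equation}\label{eq:Egamma}
E_\gamma(\tau)=-\int_\Omega U_\tau\,(\nu_\tau+\gamma)-I(U_\tau).
\end{equation}

For $b\in\R^d$, \eqref{eq:line} and \eqref{eq:schur} give
\[
\Delta_\tau\big[U(\tau,Y+b\tau)\big]\geq\frac{\det\mathbf H}{\nu_\tau+\gamma}\,(\tau,Y+b\tau).
\]
We have $\int U_\tau\nu_\tau=\iint U(\tau,Y+z+v(z)\tau)\,\Phi_\eps(Y)\,g(z)\,\d Y\,\d z$. Apply the last inequality with $b=v(z)$ to this integral, and with $b=0$ to $\gamma\int U_\tau$. Adding the results,
\begin{equation}\label{eq:lap1}
\Delta_\tau\int_\Omega U_\tau\,(\nu_\tau+\gamma)\geq\int_\Omega\det\mathbf H\,\d X .
\end{equation}
We claim that
\begin{equation}\label{eq:lap2}
\Delta_\tau I(U_\tau)=-\int_\Omega\det\mathbf H\,\d X .
\end{equation}
Together, \eqref{eq:Egamma}--\eqref{eq:lap2} give $\Delta E_\gamma\leq0$.

To prove \eqref{eq:lap2}, let $\psi\in\mathcal C_c^\infty(B_3)$, and let $a$ be the matrix of Lemma~\ref{lem:div} in $\HH^n$ with $u_2=\dots=u_n=U$. Then $\dv(a\nabla U)=\det\mathbf H$, and $\dv(a\nabla\psi)=\frac1n\Delta\psi\cdot\MA(U_\tau)$ by \eqref{eq:rankone}. Let $\xi=(0,X/R)$ be the outer normal of $B_3\times\partial\Omega$. On this boundary $U=0$ and $\nabla U=(\partial_\xi U)\xi$, so Green's formula gives
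\[
\iint\psi\det\mathbf H+\int\Delta\psi\cdot I(U_\tau)\,\d\tau=\int_{B_3\times\partial\Omega}\psi\,(\partial_\xi U)\,\langle a\xi,\xi\rangle .
\]
Write $U=(|X|^2-R^2)\widetilde U$ with $\widetilde U$ smooth. If $b=(b_0,b')\in\xi^\perp$, then the quaternionic line with direction $b$ is tangent to the boundary, and \eqref{eq:line} gives $b^*\mathbf Hb=8\widetilde U|b'|^2$. The vector $(1,0)\in\xi^\perp$ is in the kernel of this form. Hence $\langle a\xi,\xi\rangle=0$ by \eqref{eq:rankone}, and \eqref{eq:lap2} follows.
\end{proof}

\subsection{Collisions}
Consider the thin slab
\[
\Sigma\coloneqq\big\{t+t'\ii+\zeta\jj:\ |t|\leq1,\ |t'|\leq\tfrac18,\ \zeta\in\C,\ |\zeta|\leq\eps\big\}\subset B_{3/2} .
\]

\begin{lemma}\label{lem:collisions}
If $\tau=t+t'\ii+\zeta\jj\in\Sigma$, then $E(\tau)\geq cL\,\|\mu_t^\delta\|_q^q$.
\end{lemma}

\begin{proof}
Let $m$ be the image of $g\ind_{P_0}\,\d z$ under $z\mapsto z+v(z)(t+t'\ii)$. For each dyadic cube $P\subset\C^d$ of side $\delta$ with $m(P)>0$, put $\lambda_P\coloneqq(m(P)/|P|)^{1/d}$. Starting from $u=0$, apply Proposition~\ref{prop:lower} to these cubes in turn, with $a=0$, $Y=0$, $\lambda=\lambda_P$ and no subcubes. Since $\log(\delta/\eps)=L/2$, the final function $u$ satisfies
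\[
I(u)\leq\sum_P\lambda_P^n|P|\Big(\frac{\kappa L}{2n}+C\Big),
\]
and $|u|\geq\lambda_P(L/2-C)$ within distance $(3+2\sqrt d)\eps$ of $P$. This neighborhood contains the support of $\Phi_\eps(\cdot-z-v(z)\tau)$ whenever $z+v(z)(t+t'\ii)\in P$. Hence
\[
\int|u|\,\nu_\tau\geq\kappa\sum_P\lambda_P\,m(P)\Big(\frac L2-C\Big).
\]
Now $\lambda_Pm(P)=\lambda_P^n|P|=|P|(m(P)/|P|)^q$. As $L$ is large, we conclude that
\[
E(\tau)\gtrsim L\sum_P|P|\Big(\frac{m(P)}{|P|}\Big)^q .
\]
Keep only the cubes $P=Q+\ii Q'$ with $Q'\subset[\frac14,\frac34)^d$. For these, $Q'-t'v(x)\subset Q_0$ for every $x$, so $m(P)/|P|=\mu_t(Q)/|Q|$. The lemma follows.
\end{proof}

\subsection{A Newtonian estimate}
The slab $\Sigma$ has Newtonian capacity about $1/L$. This matches the factor $L$ in Lemma~\ref{lem:collisions}.

\begin{lemma}\label{lem:newton}
Let $S\geq0$ be continuous and superharmonic on $B_3$. Suppose that $S(\tau)\geq L\,p(\operatorname{Re}\tau)$ on $\Sigma$, where $p\geq0$ is measurable. Then
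\[
\int_{-1}^1p(t)\,\frac{\d t}{|t|+\eps}\lesssim S(0).
\]
\end{lemma}

\begin{proof}
The measure
\[
\d\sigma(\tau)\coloneqq\frac{\ind_\Sigma(\tau)\,\d\tau}{L\eps^2(t^2+t'^2+\eps^2)}
\]
has mass $O(1)$. Integrating first in $t'$ and $\zeta$ shows that $\int S\,\d\sigma$ dominates the integral in the statement. We claim that
\begin{equation}\label{eq:potential}
\int\frac{\d\sigma(\tau)}{|\tau-\omega|^2}\lesssim\frac1{|\omega|^2},\qquad\omega\in B_2 .
\end{equation}
On the region $|\tau-\omega|\geq|\omega|/2$ this follows from the bound on the mass. On the remaining region $t^2+t'^2+\eps^2\geq|\tau|^2\geq|\omega|^2/4$. Moreover $\int_\Sigma|\tau-\omega|^{-2}\,\d\tau\lesssim L\eps^2$, because a ball of radius $\rho$ meets $\Sigma$ in measure $O(\rho^2\min\{\rho,\eps\}^2)$. This proves \eqref{eq:potential}.

Let $\mathcal G$ be the Green function of $B_3$, which is comparable to $|\tau-\omega|^{-2}$ on $B_2\times B_2$. The Riesz decomposition gives
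\[
S=S_0+\int_{B_2}\mathcal G(\cdot,\omega)\,\d\varrho(\omega),
\]
where $\varrho$ is a positive measure and $S_0\geq0$ is harmonic on $B_2$. Apply Harnack's inequality to the first term and \eqref{eq:potential} to the second. We obtain $\int S\,\d\sigma\lesssim S(0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemmas~\ref{lem:super} and~\ref{lem:collisions}, we may apply Lemma~\ref{lem:newton} with $S=E-E_0$ and $p(t)=(c\|\mu^\delta_t\|_q^q-E_0/L)_+$.
\end{proof}

\section{Trees and sticky slope fields}\label{sec:trees}
In this section $g=1$. By \eqref{eq:nu0} and Lemma~\ref{lem:upper}(ii),
\begin{equation}\label{eq:E0}
E(0)\leq\frac{d\kappa}nL+C .
\end{equation}
We now show that the energy at any other time is smaller by at most a multiple of the cost.

\subsection{The matching lower bound}

\begin{proposition}\label{prop:match}
Let $v$ be represented by a tree $\mathcal S$ of cost $\D$, and let $\eps$ be smaller than the side of every cube of $\mathcal S$. Then
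\[
E(\tau)\geq\frac{d\kappa}nL-C\D,\qquad\tau\in B_3 .
\]
\end{proposition}

\begin{proof}
Lift the tree to $P_0$. Its cubes are now $P=Q+\ii Q'$, where $Q\in\mathcal S$ and $Q'\subset Q_0$ is any dyadic cube of the same side, and we put $w_P\coloneqq w_Q$. The lifted tree represents $v$ on $P_0$ and has the same cost. For each of its cubes $P$, let $r_P$ be the function of Proposition~\ref{prop:lower} determined by the children of $P$. Define $a_{P_0}\coloneqq0$ and, for a child $P'$ of $P$,
\[
a_{P'}\coloneqq a_P+3+\log\Big(1+\frac{3|w_{P'}-w_P|}{\ell(P')}\Big).
\]

Fix $\tau\in B_3$. We start from $u=0$ and lower $u$ once for each cube, in order of decreasing size. We claim that, when the turn of $P$ comes, the current function satisfies
\begin{equation}\label{eq:before}
u(X)\leq a_P+\log\max\{|X-w_P\tau-z|,\ell(P)\},\qquad X\in\Omega,\ z\in P .
\end{equation}
This holds for $P_0$, since $\ell(P_0)=1$.

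Assume \eqref{eq:before}. Then Proposition~\ref{prop:lower} applies to $P$ and its children, with $Y=w_P\tau$, $\lambda=1$ and $a=a_P+\log(6\ell(P))$. The new function satisfies
\begin{equation}\label{eq:after}
u(X)\leq a_P+3+\log\max\{|X-w_P\tau-z|,r_P(z)\},\qquad X\in\Omega,\ z\in P .
\end{equation}
Indeed, for $X\in O$ this is \eqref{eq:well}, as $1+\log6<3$. For $X\notin O$ it follows from \eqref{eq:before}, as $|X-w_P\tau-z|\geq\ell(P)$. Later steps only decrease $u$, so \eqref{eq:after} persists. If $z$ lies in a child $P'$, then $r_P(z)=\ell(P')$, and
\[
\max\{|X-w_P\tau-z|,\ell(P')\}\leq\Big(1+\frac{3|w_{P'}-w_P|}{\ell(P')}\Big)\max\{|X-w_{P'}\tau-z|,\ell(P')\} .
\]
So \eqref{eq:after} implies \eqref{eq:before} for $P'$, and the claim is proved.

Let $u$ be the final function, and let $P(z)$ be the smallest cube of the tree containing $z$. Then $v(z)=w_{P(z)}$ and $r_{P(z)}(z)=\eps$. By \eqref{eq:after}, we have $|u|\geq L-a_{P(z)}-5$ on the support of $\Phi_\eps(\cdot-z-v(z)\tau)$. The definition of $a_P$ gives $\int_{P_0}a_{P(z)}\,\d z\lesssim\D$. Therefore
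\[
\int|u|\,\nu_\tau\geq\kappa L-C\D .
\]
For each $z$, the sum of $\log(\ell(P)/r_P(z))$ over the cubes $P\ni z$ telescopes to $L$. Also $\sum_P|P|\lesssim\D$. Summing \eqref{eq:price} over the tree,
\[
I(u)\leq\frac\kappa nL+C\D .
\]
Subtracting the last two inequalities proves the proposition.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:sticky} and~\ref{thm:tree}}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
For small $\delta$, the number $E_0\coloneqq\frac{d\kappa}nL-C\D$ of Proposition~\ref{prop:match} is nonnegative. We have $E_0/L\leq\kappa$, and $E(0)-E_0\lesssim\D$ by \eqref{eq:E0}. Proposition~\ref{prop:main} now gives
\[
\int_{-1}^1\|\mu_t^\delta\|_q^q\,\d t\lesssim\D,
\]
uniformly in $\delta$. Since $v$ has finitely many values, $\mu_t$ has a bounded density, and $\mu^\delta_t\to\mu_t$ almost everywhere as $\delta\to0$. By Fatou's lemma, $\int_{-1}^1\|\mu_t\|_q^q\,\d t\lesssim\D$. Finally, H\"older's inequality gives
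\[
\|\A_vf\|_{L^1(Q_0)}\leq\int_{-1}^1\!\int_{\R^d}|f(t,y)|\,\mu_t(y)\,\d y\,\d t\lesssim\D^{1/q}\|f\|_n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sticky}]
It suffices to represent $v$ by a tree of cost $O(\log N\log\Lambda)$. We construct it from the top, starting with $Q_0$.

Given a cube $Q$ of the tree, let $w_Q$ be a coordinatewise median of the finite set $v(Q)$. Thus, for each $j$, at most half of the points of $v(Q)$ have $j$th coordinate greater than that of $w_Q$, and at most half have it smaller. Call a dyadic cube $Q'\subset Q$ \emph{one-sided} if some coordinate of $v-w_Q$ is positive on all of $Q'$ or negative on all of $Q'$. The cube $Q$ itself is not one-sided. Let the children of $Q$ be the maximal one-sided cubes.

By stickiness, $v$ is constant on all sufficiently small dyadic cubes. Such a cube is one-sided unless $v=w_Q$ on it. So $Q$ has finitely many children, and $v=w_Q$ on the rest of $Q$. Each child $Q'$ satisfies $\#v(Q')\leq\frac12\#v(Q)$. Hence there are at most $\log_2N$ generations below $Q_0$, each of total measure at most $1$, and the tree represents $v$.

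Let $Q''$ be the dyadic parent of a child $Q'$ of $Q$. It is not one-sided, so $w_Q$ lies in the smallest box with sides parallel to the axes which contains $v(Q'')$. So does $w_{Q'}$. By stickiness, $|w_{Q'}-w_Q|\leq2\sqrt d\,\Lambda\ell(Q')$. The cost is therefore at most $1+\log_2N\cdot\log(2+2\sqrt d\,\Lambda)$.

This proves \eqref{eq:sticky}. The volume bound follows by taking $f$ to be an indicator function, and optimality is shown in Example~\ref{ex:perron}.
\end{proof}

\begin{example}\label{ex:perron}
We use a product of classical planar Besicovitch configurations; compare \cite{Keich}. Let $m\geq2$ be even and put $t_j\coloneqq\frac12+\frac j{2m}$. For $y\in[0,1)$ with binary digits $\sigma_j$, let
\[
v_1(y)\coloneqq-\sum_{j=1}^m\frac{\sigma_j2^{-j}}{t_j},\qquad v(x)\coloneqq(v_1(x_1),\dots,v_1(x_d)).
\]
Then $v$ is $2$-sticky and has at most $N=2^{md}$ values. Let $t\in[t_{k-1},t_k]$ with $1\leq k\leq m/2$. When $\sigma_1,\dots,\sigma_k$ are fixed, $y+tv_1(y)$ ranges in an interval of length at most
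\[
\sum_{j=k+1}^m2^{-j}\Big(1-\frac t{t_j}\Big)+2^{-m}\lesssim\frac{2^{-k}}m .
\]
So the parts of the segments with $\frac12\leq t\leq\frac34$ cover a set of volume $O(m^{-d})=O((\log N)^{1-n})$. Testing \eqref{eq:sticky} on its indicator function shows that the power of $\log N$ cannot be lowered.
\end{example}

\begin{remark}
A general slope field with $N$ values may use very fine digits of $x$ to choose between distant slopes. Its cost is then not bounded in terms of $N$. This is the case of \eqref{eq:conj}, already at a single length, which our argument does not reach.
\end{remark}

\section{Finite families of convex bodies}\label{sec:bodies}
We first deduce from \eqref{eq:fixed} an estimate for bodies of bounded eccentricity. We then split an arbitrary finite family into groups of similar shape, whose unions are almost disjoint.

\subsection{Bodies of comparable shape}

\begin{proposition}\label{prop:ecc}
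Let $0<\delta\leq\frac18$. Suppose that every $K\in\mathcal K$ has diameter at most $\frac14$ and contains a ball of radius $\delta$. Then $\|\M_{\mathcal K}f\|_n\lesssim\log(1/\delta)\|f\|_n$.
\end{proposition}

\begin{proof}
We may assume that $f\geq0$ and that $\delta$ is a small power of $2$. Let $f_\rho(p)$ be the average of $f$ over the ball $B(p,\rho)$. For $p\in K\in\mathcal K$, put $W\coloneqq2(K-K)$. Then $|W|\lesssim|K|$ and $B(0,4\delta)\subset W\subset\overline B(0,\frac12)$. Also $\int_Kf\leq\int_{p+W}f_\delta$. In polar coordinates about $p$, this gives
\[
\frac1{|K|}\int_Kf\lesssim\sup_{\omega\in\mathbb S^{n-1}}\int_0^{1/2}f_\delta(p+\rho\omega)\,\frac{\d\rho}{\rho+\delta}.
\]
Split the sphere according to the largest coordinate of $\omega$, permute coordinates, and linearize the supremum. It is then enough to bound
\[
Tf(s,x)\coloneqq\int_{-1}^1f_\delta\big(s+t,x+tv(s,x)\big)\,\frac{\d t}{|t|+\delta},
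\]
where $v$ is measurable with values in $[-1,1]^d$. This operator is local at unit scale, so we may restrict to $x\in Q_0$.

Let $g\geq0$ be bounded on $\R\times Q_0$, and let $\mu_{s,t}$ be the measure of Section~\ref{sec:time} associated with $v(s,\cdot)$ and $g(s,\cdot)$. If $y$ and $y'$ lie in a cube of side $\delta$, then $f_\delta(s,y)\lesssim f_{n\delta}(s,y')$. Hence, by H\"older's inequality and \eqref{eq:fixed},
\begin{align*}
\int g\,Tf&\lesssim\int_\R\int_{-1}^1\int_{\R^d}f_{n\delta}(s+t,y)\,\mu^\delta_{s,t}(y)\,\d y\,\frac{\d t}{|t|+\delta}\,\d s\\
&\lesssim\big(\log(1/\delta)\|f\|_n^n\big)^{1/n}\big(\log(1/\delta)\|g\|_q^q\big)^{1/q} .\qedhere
\end{align*}
\end{proof}

\subsection{Grouping by shape}
For convex bodies $K$ and $K'$, let $\Delta(K,K')$ be the least $\sigma\geq0$ such that
\[
\e^{-\sigma}(K-K)\subset K'-K'\subset\e^\sigma(K-K).
\]
This pseudometric is invariant under invertible linear maps.

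\begin{lemma}\label{lem:clusters}
Let $N\geq2$. Every family of convex bodies can be split into $C$ subfamilies, each of which is partitioned into groups with the following properties.
\begin{enumerate}
\item[\textup{(i)}] If $K$ and $K'$ are in the same group, then $\Delta(K,K')\lesssim\log N$.
\item[\textup{(ii)}] If $K$ and $K'$ are in different groups of the same subfamily, then $|K\cap K'|\leq N^{-2}\max\{|K|,|K'|\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the inequality in (ii) fails for two bodies $K,K'$, and let $W$ be the difference body of $K\cap K'$. It is a symmetric convex subset of $K-K$, of volume at least $cN^{-2}|K-K|$. After a linear map, $K-K$ lies between the balls of radii $1$ and $\sqrt n$, by John's theorem. Then $W$ has width at least $cN^{-2}$ in every direction, so $cN^{-2}(K-K)\subset W\subset K'-K'$. By symmetry, $\Delta(K,K')\lesssim\log N$. Thus (ii) holds if different groups are at distance more than $C\log N$.

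By John's theorem again, each body is at distance $O(1)$ from an ellipsoid centered at the origin. These ellipsoids form the symmetric space $\mathrm{GL}_n(\R)/\mathrm O(n)$, a homogeneous Hadamard manifold. On it, $\Delta$ is comparable to the Riemannian distance: they are the $\ell^\infty$ and $\ell^2$ norms of the logarithms of the relative semiaxes.

Lang and Schlichenmaier \cite[\S3]{LS} proved that every homogeneous Hadamard manifold has finite Nagata dimension. By \cite[Proposition 2.5]{LS}, this means that there are constants $k$ and $C$ with the following property. For every $\sigma>0$, the manifold is covered by $k$ families of sets of diameter at most $C\sigma$, and points in different sets of the same family are at distance more than $\sigma$. Take $\sigma$ to be a large multiple of $\log N$, and assign each body to one set containing its ellipsoid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bodies}]
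Let $f\geq0$. By subadditivity, we may assume that $\mathcal K$ is one of the subfamilies of Lemma~\ref{lem:clusters}. For $K\in\mathcal K$, let $K^\flat$ be obtained from $K$ by removing every body $K'$ which belongs to another group and has $|K'|\leq|K|$. By (ii), $|K\setminus K^\flat|\leq|K|/N$. For a group $\mathcal C$, put $Z_{\mathcal C}\coloneqq\bigcup_{K\in\mathcal C}K^\flat$. The sets $Z_{\mathcal C}$ are pairwise disjoint.

For $K\in\mathcal C$, H\"older's inequality gives
\[
\frac1{|K|}\int_Kf\leq\frac1{|K|}\int_Kf\ind_{Z_{\mathcal C}}+N^{-1/q}\Big(\frac1{|K|}\int_Kf^n\Big)^{1/n}.
\]
Consequently,
\[
\|\M_{\mathcal K}f\|_n^n\lesssim\sum_{\mathcal C}\|\M_{\mathcal C}(f\ind_{Z_{\mathcal C}})\|_n^n+N^{-d}\sum_{K\in\mathcal K}\int_Kf^n .
\]
The last term is at most $\|f\|_n^n$. By (i) and John's theorem, a linear map brings each group to the position of Proposition~\ref{prop:ecc} with $\delta=N^{-C}$, and this does not change the operator norm. So the first sum is $O((\log N)^n\|f\|_n^n)$, which proves the upper bound.

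For the lower bound we use the usual radial example. Let $\rho\geq2$. For $k\in\mathbb Z^n$ with $|k|\leq\rho$, let $K_k$ be the convex hull of $[0,1]^n$ and $k+[0,1]^n$. There are $O(\rho^n)$ such bodies. Let $f(p)\coloneqq(1+|p|)^{-1}$ for $|p|\leq\rho+\sqrt n$, and $f\coloneqq0$ elsewhere. The average of $f$ over $K_k$ is at least $c\log(2+|k|)/(1+|k|)$. Summing over the cubes $k+[0,1]^n$, we get $\|\M_{\mathcal K}f\|_n^n\gtrsim(\log\rho)^{n+1}$, while $\|f\|_n^n\lesssim\log\rho$.
\end{proof}

\end{document}
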